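# FO²(<,+1,∼) on data trees and reachability in extended branching vector addition systems are decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that reachability is decidable for extended branching vector addition systems (EBVASS). We also prove that the two-variable logic FO²(<,+1,∼) has a decidable satisfiability problem on finite unranked data trees, even with the document order, and that emptiness of the data tree automata DTA# is decidable. All three results come from one theorem on *nested systems*, which combine branching, Presburger-definable merging of counters and nested zero tests. In a nested system, every semilinear set that contains the reachable configurations contains a semilinear inductive invariant.

## Introduction

In a data tree, each node of a finite unranked ordered tree holds a letter from a finite alphabet and a value from an infinite set. Such trees abstract XML documents, and the two-variable logic FO²(<,+1,∼) is a standard language for reasoning about them. Its binary predicates are child, next sibling, descendant, following sibling and data equality. Satisfiability is decidable on data words [3], and on data trees without descendant and following sibling [4]. The full logic is at least as hard as reachability in branching vector addition systems with states (BVASS) [4].

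Jacquemard, Segoufin and Dimino [8] introduced the automata DTA# and the counter model EBVASS. At a branching node, an EBVASS may pair any number of tokens of the left child with tokens of the right child and turn each pair into a new token. Their main theorem states that satisfiability of the logic, emptiness of DTA# and reachability in EBVASS are inter-reducible, and they ask whether these problems are decidable. Reachability has since been proved decidable for pushdown VASS [7] and for BVASS [2]. The latter paper leaves EBVASS open, together with the question whether their reachability sets are almost semilinear.

We show that all three problems are decidable (Theorem 17). The result also covers the document order and the non-commutative EBVASS proposed at the end of [8].

We work with a more general model, nested systems. In Section 2 we show that their reachability sets are finite unions of translated periodic sets with polyhedral closed cones. In Section 3 we deduce that non-reachability is always witnessed by a semilinear inductive invariant. In Section 4 we reduce each of the three problems directly to nested systems.

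**Related work.** Deciding reachability through semilinear invariants, and separating almost semilinear sets by linearization, are ideas of Leroux [10]. Our order on runs extends those of Jančar [9] and Leroux for VASS and of Bizière, Leroux and Sutre [1] for BVASS, with a gap condition in the style of Friedman [12]. Induction on downward-closed sets of runs follows Leroux and Schmitz [11]. Guttenberg, Czerwiński and Lasota [6] treat nested zero tests without branching through monotone transition relations.

The closest work is [2]. Our stable sets play the role of its attractors, and our choice of a maximal type corresponds to its choice of a bottom component. The geometry used there comes from a bound on the branching complexity of runs [1]. We use no such bound, and we replace the termination argument of [2] by compactness.

## 1. Preliminaries

**Periodic sets.** Subspaces, affine subspaces and polyhedral cones are always rational. We embed $\mathbb R^n$ in $\mathbb R^{n+1}$ by appending a zero. Semilinear sets are the sets definable in Presburger arithmetic.

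A set $P\subseteq\mathbb Z^n$ is *periodic* if it contains $0$ and is closed under addition. We write $\mathbb ZP$ for the group it generates, $\operatorname{cone}P$ for the **closed** convex cone it generates, and $\operatorname{ri}$ for relative interior. The periodic set generated by $F$ is $F^*$. For a subspace $V$, a *$V$-coordinate* is a coordinate that does not vanish identically on $V$. A vector of $V$ is *positive* if all its $V$-coordinates are strictly positive.

**Lemma 1.** *Let $P$ be periodic, $x\in\mathbb ZP$ and $w\in\mathbb ZP\cap\operatorname{ri}\operatorname{cone}P$. Then $x+kw\in P$ for all large $k$. In particular, every rational point of $\operatorname{ri}\operatorname{cone}P$ has a positive multiple in $P$.*

*Proof.* Choose a finite $F\subseteq P$ with $\mathbb ZF=\mathbb ZP$ and $w\in\operatorname{ri}\operatorname{cone}F$. Some multiple $hw$ is a combination of all of $F$ with positive integer coefficients. Each of $x,x+w,\dots,x+(h-1)w$ is an integer combination of $F$, and adding $hw$ often enough makes its coefficients nonnegative. ∎

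**Sources.** A *source* is a set with a well-quasi-order (wqo) $\sqsubseteq$ and a monotone map $\operatorname{val}$ into some $\mathbb N^n$, satisfying *amalgamation*: if $\omega\sqsubseteq\omega_1,\omega_2$, then some $\omega_3\sqsupseteq\omega_1,\omega_2$ has value $\operatorname{val}\omega_1+\operatorname{val}\omega_2-\operatorname{val}\omega$.

For $\omega\sqsubseteq\omega'$, the *increment* of $\omega'$ over $\omega$ is $\operatorname{val}\omega'-\operatorname{val}\omega$. Let $P_\omega$ be the set of increments over $\omega$. A *family* is a pair $a=(\omega,V)$ with $V$ a subspace. Its *members* are the $\omega'\sqsupseteq\omega$ with increment in $V$, and its cone is $K(a)=\operatorname{cone}(P_\omega\cap V)$. It is *tight* if $P_\omega\cap V$ spans $V$.

A source is *polyhedral* if all its families have polyhedral cones. Every semilinear subset of $\mathbb N^n$ is the value set of a polyhedral source, namely a finite disjoint union of sets $\mathbb N^m$ with affine value maps.

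**Lemma 2.**

1. *$P_\omega$ is periodic, and $\omega\sqsubseteq\omega'$ implies $P_\omega\subseteq P_{\omega'}$.*
2. *The increment between two comparable members of $a$ lies in $K(a)$.*
3. *If $Q\subseteq P_\omega$ is periodic, each member of $(\omega,\operatorname{span}Q)$ is below an element whose increment over $\omega$ is in $Q$.*

*Proof.* Item 1 is amalgamation. For item 2, the increment can be added any number of times to the smaller member. For item 3, let $p$ be the increment of the member and write $kp+q=q'$ with $k\ge1$ and $q,q'\in Q$. Amalgamate $k$ copies of the member with an element of increment $q$. ∎

**Nested systems.** A *nested system* has finitely many states $q$, each with a dimension $d_q$. A configuration is a pair $(q,x)$ with $x\in\mathbb N^{d_q}$. Some states are *input states* and carry a source with values in $\mathbb N^{d_q}$. The others are *rule states*, which we order totally by nondecreasing dimension.

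There are finitely many rules. A rule has $k\le2$ argument states $q_i$, a result state $q$ that is a rule state, and affine maps with coefficients in $\mathbb N$:
$$x_i(w)=x_i+X_iw\in\mathbb N^{d_{q_i}},\qquad z(w)=z+Zw\in\mathbb N^{d_q}\qquad(w\in\mathbb N^m).$$
For every parameter vector $w$, it derives $(q,z(w))$ from the configurations $(q_i,x_i(w))$.

Rules must be *monotone*: for each $i$ and each counter $c\le\min(d_{q_i},d_q)$, some parameter adds one to counter $c$ in $x_i$ and in $z$, and has no other effect. We write $D_iu$ for the parameter vector that adds $u$ in this way. Nothing is required of the other counters, so passing to a state of smaller dimension can test them for zero.

A *run* is a finite derivation tree. Each node is labelled by a rule and a parameter vector, except for leaves at input states. These are labelled by source elements, called the *inputs* of the run. The value of a run is the vector at its root. An *inductive invariant* is a set of configurations that contains all source values and is closed under the rules.

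*Adding a register* means giving every state a new counter, placed before the old ones. It is zero on the old inputs, and every rule sums it over its arguments.

**The order on runs.** At an input state we use the order of the source. Let $\sigma,\rho$ be runs at a rule state $q$.

- $\sigma\sqsubseteq^\circ\rho$ if their roots use the same rule, with parameters $w\le w'$, and corresponding immediate subruns are related by $\sqsubseteq$.
- $\sigma\sqsubseteq\rho$ if $\operatorname{val}\sigma\le\operatorname{val}\rho$ and $\sigma\sqsubseteq^\circ\rho'$ for a subrun $\rho'$ of $\rho$ such that all states on the path from $\rho'$ to the root are at least $q$.

These embeddings compose, so both relations are quasi-orders.

A *context* $E$ is a run with one hole. Suppose that $u\geq0$ uses only counters present in every state on the path from the hole to the root. Adding the vectors $D_iu$ along that path gives the *shifted* context $E+u$, whose hole and root values are larger by $u$. If $\sigma\sqsubseteq\sigma'$ with increment $u$, then $E[\sigma]\sqsubseteq(E+u)[\sigma']$.

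All our inductions remove the least rule state. We call it $o$, write $l=d_o$, and call runs at $o$ *outer*. The *inner system* is obtained by deleting the rules with result $o$ and making $o$ an input state. A *block* is one of the deleted rules applied to runs of the inner system. Its inputs at $o$ are its *children*. When the source at $o$ consists of the outer runs, the runs and orders at other states are unchanged, and blocks are the outer runs ordered by $\sqsubseteq^\circ$.

For outer runs, write $\sigma\preceq\rho$ if $\sigma\sqsubseteq\rho'$ for some outer subrun $\rho'$ of $\rho$. Then $\sigma\sqsubseteq\rho$ holds exactly when $\sigma\preceq\rho$ and $\operatorname{val}\sigma\le\operatorname{val}\rho$.

Finally, write $x\to z$ if some context with hole and root at $o$ has hole value $x$ and root value $z$. This relation is reflexive and transitive, and $x\to z$ implies $x+u\to z+u$ for $u\in\mathbb N^l$.

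**Lemma 3.** *The runs at each state form a source. So do the blocks under $\sqsubseteq^\circ$, and $\preceq$ is a wqo.*

*Proof.* We prove the wqo property by induction on the number of rule states, assuming only that the inputs are wqos. If $\preceq$ is not a wqo, take a bad sequence that is minimal with respect to size. By the usual Nash-Williams argument, the children of its terms are well-quasi-ordered by $\preceq$, hence by $\sqsubseteq$ (Dickson's lemma). By induction and Dickson's lemma, the blocks over these children are well-quasi-ordered by $\sqsubseteq^\circ$. This contradicts badness. The claim at the other states follows from the induction hypothesis.

We prove amalgamation by induction on $\sigma$. Let $\sigma\sqsubseteq\rho_1,\rho_2$ and $c=\operatorname{val}\sigma$. Write $\rho_i=E_i[\rho_i']$ with $\sigma\sqsubseteq^\circ\rho_i'$, $\operatorname{val}\rho_i'=c+u_i$ and $\operatorname{val}\rho_i=c+v_i$. Amalgamate the immediate subruns and use the root parameter $w_1+w_2-w$. This gives $\rho'\sqsupseteq^\circ\rho_1',\rho_2'$ of value $c+u_1+u_2$. The condition on paths allows us to form $(E_2+v_1)[(E_1+u_2)[\rho']]$, which is the required run. ∎

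## 2. From runs to polyhedral cones

This section proves the following theorem.

**Theorem 4.** *If the input sources of a nested system are polyhedral, so is the source of runs at each state.*

The induction needs a stronger statement, which describes how a cone depends on arbitrary input sources.

### 2.1. Presentations

Fix a number $g$ that does not exceed the dimension of any rule state. A *presentation* of a family $a=(\sigma,V)$ consists of finitely many tight families $a_j=(\omega_j,V_j)$ of the input sources and a polyhedral cone $\Gamma\subseteq V\times\prod_jV_j$, with four properties.

- **(P1)** If $\rho'\sqsubseteq\rho$ are members of $a$, then $(\operatorname{val}\rho-\operatorname{val}\rho',y)\in\Gamma$ for some $y$. Here each $y_j$ is a sum of increments between members $\omega'\sqsubseteq\omega$ of $a_j$ such that $\omega$ is an input of $\rho$.
- **(P2)** If $(z,y)\in\Gamma$ and $y_j\in K(a_j)$ for all $j$, then $z\in K(a)$.
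- **(P3)** Each member of $a_j$ is below an input of some member of $a$.
- **(P4)** Let $\omega$ be a member of $a_j$, and let $U\subseteq V\cap\mathbb R^g$ be a subspace spanned by elements of $P_\omega$. Then $U\subseteq V_j$. Moreover, for every nonnegative $u\in U$, the vector with $z=y_j=u$ and all other components zero is in $\Gamma$.

**Proposition 5.** *Every family of runs has a presentation.*

Theorem 4 follows. Indeed, if the $K(a_j)$ are polyhedral, then (P1), (P2) and Lemma 2 give
$$K(a)=\{z:(z,y)\in\Gamma\text{ for some }y\in\textstyle\prod_jK(a_j)\}.$$

It suffices to present tight families. Replacing $V$ by $\operatorname{span}(P_\sigma\cap V)$ changes neither the members nor the cone. By (P3) and shifting, any $U$ as in (P4) lies in this span.

A tight family of an input source presents itself, with $\Gamma$ the diagonal. A family with a polyhedral cone also has a presentation with the empty list and $\Gamma=K(a)$.

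**Lemma 6 (substitution).** *Suppose that a family $a_j$ listed in a presentation of $a$ has a presentation itself. Replacing $a_j$ by the list of that presentation gives a presentation of $a$.*

*Proof.* Join the two cones along $y_j$ and project $y_j$ away. Properties (P1) and (P2) are immediate. Property (P3) holds because $\rho\sqsubseteq\rho'$ implies that each input of $\rho$ is below an input of $\rho'$.

For (P4), let $\omega$ belong to one of the new families. Some member $\rho$ of $a_j$ has an input above $\omega$. By shifting, $U$ is spanned by elements of $P_\rho$. So (P4) applies first to $a$ and then to $a_j$, and the two resulting vectors join. ∎

Given a rule and a source for each argument, the *applications* of the rule are the tuples $(w,(\omega_i)_i)$ with $\operatorname{val}\omega_i=x_i(w)$. They form a source, with the componentwise order and value $z(w)$.

**Lemma 7.** *Every family of applications of a rule has a presentation over the argument sources.*

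*Proof.* Let the family be $a=((w^\circ,(\sigma_i)_i),V)$. The parameter increments of its members form the periodic set
$$Q=\{w\in\mathbb N^m: Zw\in V\text{ and }X_iw\in P_{\sigma_i}\text{ for all }i\}.$$
Put $V_i=X_i(\operatorname{span}Q)$, $a_i=(\sigma_i,V_i)$ and
$$\Gamma=\{(Zw,(X_iw)_i): w\in\operatorname{span}Q,\ w\ge0\}.$$
Property (P1) is immediate, and (P3) follows from Lemma 2(3).

For (P2), let $w\in\operatorname{span}Q$ satisfy $w\ge0$ and $X_iw\in K(a_i)$. Choose $w^*\in Q\cap\operatorname{ri}\operatorname{cone}Q$. It is positive in $\operatorname{span}Q$. Also $X_iw^*\in\operatorname{ri}K(a_i)$, because $X_iQ$ spans $V_i$. For $\varepsilon>0$, every rational point of $\operatorname{span}Q$ close enough to $w+\varepsilon w^*$ therefore has a multiple in $Q$, by Lemma 1. Hence $w\in\operatorname{cone}Q$ and $Zw\in K(a)$.

For (P4), let $\omega$ be a member of $a_i$ and $p\in P_\omega\cap U$. By Lemma 2(3), we may assume that the increment of $\omega$ is $X_iw$ with $w\in Q$. Then $w+D_ip\in Q$. Thus $D_iU\subseteq\operatorname{span}Q$, and the parameters $D_iu$ give the required vectors. ∎

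### 2.2. Shadows

The *shadow* $J(a)$ of a family of outer runs is the $\preceq$-downward closure of its set of members. Since $\preceq$ is a wqo, inclusion of shadows is well-founded. We use two facts.

**(F1)** If $\sigma\preceq\rho$ and $\sigma\sqsubseteq\sigma'$ with increment $p$, then some $\rho'\sqsupseteq\rho$ with increment $p$ satisfies $\sigma'\preceq\rho'$. To see this, amalgamate $\sigma'$ with a subrun of $\rho$ above $\sigma$, and shift the context of that subrun. In particular $P_\sigma\subseteq P_\rho$.

**(F2)** Let $c=\operatorname{val}\sigma$, and let $\rho\in J(\sigma,V)$ be above $\sigma$ with increment $p$. Then $c+p+u\to c+v$ for some $u\in P_\rho$ and $v\in V\cap\mathbb N^l$. Indeed, some member of $(\sigma,V)$ has a subrun above $\rho$.

**Lemma 8.** *If $\sigma\in J(\sigma',V')$ and $V\subseteq V'$, then $J(\sigma,V)\subseteq J(\sigma',V')$ and $K(\sigma,V)\subseteq K(\sigma',V')$.*

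*Proof.* Apply (F1) to a member $\rho\succeq\sigma$ of $(\sigma',V')$, and use Lemma 2(2). ∎

**Lemma 9.** *Let $V\subseteq V'$, with $(\sigma,V')$ tight and $J(\sigma,V')=J(\sigma,V)$. Then $K(\sigma,V)=K(\sigma,V')\cap V$.*

*Proof.* One inclusion is clear. For the other, choose runs $\rho_j\sqsupseteq\sigma$ whose increments $p_j$ form a basis of $V'$. By (F2), $c+p_j+u_j\to c+v_j$ with $u_j\in P_{\rho_j}$ and $v_j\in V\cap\mathbb N^l$.

Let $\kappa\in K(\sigma,V')\cap V$ and $\varepsilon>0$. Within distance $\varepsilon$ of $\kappa$, choose a rational multiple $p$ of an element of $P_\sigma\cap V'$, and a nonnegative rational $r\in V$. Write
$$p+\sum_j\beta_jp_j=r+\sum_j\alpha_jp_j$$
with positive rationals $\alpha_j,\beta_j=O(\varepsilon)$. For a suitable integer $h$, amalgamation gives a run above all the $\rho_j$ whose increment over $\sigma$ is $h$ times the left side. We can add the increments $h\alpha_ju_j$ to this run. The resulting value satisfies
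$$c+hr+\sum_jh\alpha_j(p_j+u_j)\ \to\ c+hr+\sum_jh\alpha_jv_j.$$
Hence $r+\sum_j\alpha_jv_j\in K(\sigma,V)$. Let $\varepsilon$ tend to $0$. ∎

### 2.3. Proof of Proposition 5

We use induction on the number of rule states. The case of input states only was noted above. By the induction hypothesis and Lemmas 6 and 7, every family of blocks has a presentation whose list consists of outer families and families of the original inputs. The same holds for families of runs of the inner system. By substitution, it remains to present the outer families.

Let $(\sigma,V)$ be a tight outer family with shadow $J$. By a second induction, all outer families with a strictly smaller shadow have presentations.

**Making $V$ maximal.** Choose $V'\supseteq V$ maximal such that some tight family $(\sigma',V')$ has shadow $J$. Some member of $(\sigma,V)$ is $\succeq\sigma'$, so $(\sigma,V')$ is tight by (F1). Its shadow is $J$ by Lemma 8.

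A presentation of $(\sigma,V')$, restricted by the condition $z\in V$, is a presentation of $(\sigma,V)$. Here (P2) follows from Lemma 9, and (P3) from the equality of the shadows. We may thus assume $V=V'$.

Call an outer run $\rho$, and the family $(\rho,V)$, *top* if this family is tight and has shadow $J$. By Lemma 8, all top families have the same cone $K$. By (F1) and Lemma 8, every run of $J$ that is $\succeq$ a top run is top.

**Lemma 10.** *The increment between top runs $\rho\sqsubseteq\rho'$ lies in $V$. Hence the values of top runs lie in a finite set $\Sigma$ of cosets of $V$.*

*Proof.* Let $c=\operatorname{val}\rho$ and let $p$ be the increment. By (F2), $c+p+u\to c+v$ with $u\in P_{\rho'}$ and $v\in V\cap\mathbb N^l$. Put $W=V+\mathbb Rp+\mathbb Ru$. The family $(\rho',W)$ is tight.

Take any of its members. Amalgamate enough copies of it to clear denominators, and then add increments $p$, $u$ and a large positive element of $P_{\rho'}\cap V$. We obtain a larger run of value $c+v'+k(p+u)$, with $v'\in V\cap\mathbb N^l$ and $k\in\mathbb N$. This value leads to $c+v'+kv$, so the member is in $J$.

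Thus $(\rho',W)$ has shadow $J$, and maximality gives $W=V$. The second claim follows from the wqo property. ∎

**Moves.** A vector $\gamma\in V$ is a *move* if, for every positive $\kappa\in K$, we have $\kappa+\varepsilon\gamma\in K$ for all small $\varepsilon>0$. Since $K$ is convex, moves form a convex cone.

Every nonnegative move lies in $K$. Indeed, fix a positive $\kappa\in K$. The set of $t\ge0$ with $\kappa+t\gamma\in K$ is a closed interval that can always be extended to the right, so it is unbounded.

We now construct a polyhedral cone of moves that accounts for all increments between top runs.

**Base blocks.** Choose a finite set $\mathcal B_1$ of top runs such that every top run is $\sqsupseteq^\circ$ one of them with value in the same coset. For $b\in\mathcal B_1$, let $a_b$ be the family of blocks $(b,V)$.

We also need blocks in which one child is replaced by a hole. Add $1+l$ registers to the inner system, and extend its source at $o$ by a copy of $\mathbb N^l$ in which the *hole* $x$ has value $(1,x,x)$. A block with exactly one hole then has value $(1,x,z)$, where $x$ and $z$ are its hole and root values.

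Consider all blocks obtained from a top run by replacing a top child with a hole. By the wqo property and Lemma 10, finitely many of them form a set $\mathcal B_2$ such that each is above an element of $\mathcal B_2$ with the same hole and root cosets. For $b\in\mathcal B_2$, let $a_b=(b,\{0\}\times V\times V)$.

We write increments in $a_b$ as $(x,z)$, with $x=0$ for $b\in\mathcal B_1$. These families have two properties.

1. Every member of $a_b$ becomes a run of $J$ after shifting and filling its hole, if it has one.
2. If $(x,z)\in K(a_b)$, $\kappa\in K$ and $\kappa-x$ is positive, then $\kappa-x+z\in K$.

Both are clear for $\mathcal B_1$. Let $b\in\mathcal B_2$ come from the top run $\pi$ with top child $\pi'$, and take a member with increment $(x,z)$. For any $p\in P_{\pi'}\cap V$ with $p\ge x$, shift the member by $p-x$ and fill its hole with a run above $\pi'$ of increment $p$. The result is a member of $(\pi,V)$ with increment $p-x+z$. This gives property 1, and property 2 follows by scaling and taking limits.

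**Their presentations.** The first induction hypothesis gives a presentation of each $a_b$. Families of holes have polyhedral cones, so we substitute them away.

Every listed outer family $(\omega_j,V_j)$ has its shadow inside $J$, by (P3) and property 1. If that shadow is strictly smaller, substitute a presentation of the family. Otherwise the family has a member $\omega\succeq\sigma$, so $V$ is spanned by elements of $P_\omega$. Then (P4) gives $V\subseteq V_j$, and $V_j=V$ by maximality. Such a family is top.

We are left with a cone $\Gamma_b$ in variables $(x,z,y,y')$, where $y=(y_1,\dots,y_t)$ corresponds to top families and $y'$ to input families. Define the *net* of such a vector as
$$\gamma=z-x-\sum_{j=1}^t y_j\in V.$$

*If every component of $y'$ lies in the cone of its family, then $\gamma$ is a move.* To prove this, let $\kappa\in K$ be positive and put $\kappa'=\kappa/(t+1)$. For small $\varepsilon$, the vectors $\kappa'-\varepsilon x$ and $u_j=\kappa'-\varepsilon y_j$ are positive. By (P4), applied with $U=V$,
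$$\Bigl(\varepsilon x,\ \varepsilon z+\sum_ju_j,\ (\kappa',\dots,\kappa'),\ \varepsilon y'\Bigr)\in\Gamma_b.$$
By (P2), its first two components form a vector of $K(a_b)$. Property 2, applied to $\kappa'$, gives
$$\kappa'-\varepsilon x+\varepsilon z+\sum_ju_j=\kappa+\varepsilon\gamma\in K.$$

**Cycles.** Form a graph on $\Sigma$ with one edge for each $b\in\mathcal B_2$, from its hole coset to its root coset. The weight of the edge is the root value of $b$ minus its hole value.

*The weight $\gamma$ of a cycle is a move.* Indeed $\gamma\in V$, and $x\to x+\gamma$ for every $x$ in the initial coset whose $V$-coordinates are large enough. Take a top run $\pi$ of value $c$ in that coset. Let $p\in P_\pi\cap V$ and a rational $\varepsilon>0$ be such that $p$ and $p+\varepsilon\gamma$ are positive. Iterating the cycle gives $c+np\to c+n(p+\varepsilon\gamma)$ for suitable large $n$. Hence $p+\varepsilon\gamma\in K$, and the claim follows by scaling and taking limits.

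**The presentation of $(\sigma,V)$.** Take the disjoint union of the lists of input families of all the $\Gamma_b$. Let $C$ be the sum of the following polyhedral cones:

- for each $b$, the image of $\Gamma_b$ under $(x,z,y,y')\mapsto(\gamma,y')$, where $\gamma$ is the net;
- for each simple cycle of weight $\gamma$, the ray spanned by $(\gamma,0)$.

Put $\Gamma=\{(z,y')\in C:z\ge0\}$.

For (P2), the hypothesis makes $z$ a nonnegative sum of moves, so $z\in K$. Property (P3) follows from (P3) for the $a_b$, property 1 and $J=J(\sigma,V)$. Property (P4) is inherited from the $\Gamma_b$.

We prove (P1) for all top runs $\rho'\sqsubseteq\rho$, by induction on the size of $\rho$. There are outer subruns $\pi_0,\dots,\pi_n=\rho$, each a child of the next, with $\rho'\sqsubseteq^\circ\pi_0$. They are all top. By Lemma 10, the values of $\rho'$, $\pi_0$ and $\rho$ lie in one coset.

The runs $\rho'$ and $\pi_0$ are members of a common $a_b$ with $b\in\mathcal B_1$. Each $\pi_{i+1}$, with $\pi_i$ replaced by a hole, is a member of some $a_{b_i}$ with $b_i\in\mathcal B_2$. Apply (P1) for these families to
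$$\operatorname{val}\rho-\operatorname{val}\rho'=(\operatorname{val}\pi_0-\operatorname{val}\rho')+\sum_{i<n}(\operatorname{val}\pi_{i+1}-\operatorname{val}\pi_i).$$
The right side becomes a sum of three kinds of terms:

- the weights of the $b_i$, which form a closed walk and so split into simple cycles;
- nets of vectors in the $\Gamma_b$, whose components $y'$ have the form required in (P1);
- increments between top runs, the larger of which is a proper subrun of $\rho$.

The induction hypothesis applies to the terms of the last kind. Summing gives the required vector of $C$, and its first component is nonnegative. This proves Proposition 5 and Theorem 4. ∎

## 3. From polyhedral cones to invariants

We now prove the main theorem on nested systems.

**Theorem 11.** *In a nested system with polyhedral input sources, every semilinear set $S$ that contains the reachable configurations contains a semilinear inductive invariant.*

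**Corollary 12.** *Given a nested system without input states and a semilinear set of configurations, it is decidable whether some configuration of that set is reachable.*

*Proof.* Enumerate in parallel the runs and the semilinear sets. Whether a semilinear set is an inductive invariant disjoint from the target is a sentence of Presburger arithmetic. By Theorem 11, one of the two searches succeeds. ∎

### 3.1. Tame sets and types

A set is *tame* if it is the image of the value set of a polyhedral source under a semilinear relation. Tame sets are closed under such images, and hence under intersection with semilinear sets.

*Every tame set is a finite union of sets $c+P$, with $P$ periodic and $\operatorname{cone}P$ polyhedral.* To see this, split the relation into linear sets $\{(x(w),z(w)):w\in\mathbb N^m\}$. The pairs $(w,\omega)$ with $\operatorname{val}\omega=x(w)$, given the value $w$, form a polyhedral source. This follows from the proofs of (P1) and (P2) in Lemma 7, which do not use monotonicity. The wqo property puts its value set in the stated form, and the affine map $z$ preserves that form.

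A *type* is an ultrafilter of the Boolean algebra of semilinear subsets of $\mathbb N^n$. Types form a compact space whose clopen sets correspond to the semilinear sets. For any $X\subseteq\mathbb N^n$, let $\operatorname{cl}X$ be the closed set of types all of whose elements meet $X$. Let $\operatorname{aff}\tau$ be the least affine subspace whose set of points in $\mathbb N^n$ belongs to $\tau$, and let $V_\tau$ be its direction.

**Lemma 13.**

1. *Let $X$ be tame, $\tau\in\operatorname{cl}X$ and $S\in\tau$. Then $\tau$ contains a linear set $c+F^*\subseteq S$ such that $F$ spans $V_\tau$, and $y+kw\in X$ for all large $k$ whenever $y\in c+\mathbb ZF$ and $w\in\mathbb ZF\cap\operatorname{ri}\operatorname{cone}F$.*
2. *Disjoint tame sets have disjoint closures, so a semilinear set separates them.*

*Proof.* For item 1, decompose $X\cap\operatorname{aff}\tau$, and choose a piece $c'+P$ whose closure contains $\tau$. Then $P$ spans $V_\tau$. The semilinear set $c'+(\mathbb ZP\cap\operatorname{cone}P)$ contains this piece, so it belongs to $\tau$. Its intersection with $S$ has a linear component $c+F^*$ in $\tau$. The set $F$ spans $V_\tau$ and lies in $\mathbb ZP\cap\operatorname{cone}P$, so Lemma 1 applies.

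For item 2, suppose $\tau\in\operatorname{cl}X\cap\operatorname{cl}Y$. Apply item 1 to $X$, and then to $Y$ inside the linear set just obtained. If the second linear set is $c+F^*$, then $c+k\sum F\in X\cap Y$ for large $k$. ∎

### 3.2. Reduction to the outer state

We prove Theorem 11 by induction on the number of rule states. If there are none, take $S$ itself. Assume from now on that the theorem holds for systems with fewer rule states than the given one.

**Lemma 14.** *Give the inner system polyhedral sources, and possibly registers. Let $Y$ be a semilinear set containing the values of all its blocks. Then the inner system has a semilinear inductive invariant that the rules with result $o$ map into $Y$.*

*Proof.* Consider a binary rule with result $o$. Let $R_1,R_2$ be the sets of reachable values at its argument states, and let $B$ be the semilinear set of pairs that it can map outside $Y$. By Theorem 4 and Lemma 13, some semilinear $S_1\supseteq R_1$ avoids
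$$\{x:(x,y)\in B\text{ for some }y\in R_2\}.$$
The set $S_2=\{y:(x,y)\notin B\text{ for all }x\in S_1\}$ is semilinear and contains $R_2$. The rule maps $S_1\times S_2$ into $Y$.

For a unary rule, take the arguments all of whose results are in $Y$. Intersect these constraints over all the rules and apply the induction hypothesis. ∎

Let $R$ be the set of values of outer runs. From now on the children of a block may be arbitrary vectors of $\mathbb N^l$, while its other inputs come from the given sources.

**Proposition 15.** *For every semilinear $S_0\supseteq R$, there is a semilinear $A$ with $R\subseteq A\subseteq S_0$ that contains the value of every block whose children are in $A$.*

This completes the induction, as follows. Apply the induction hypothesis to the inner system over the outer runs. It gives an invariant $\mathcal I_1\subseteq S$, whose component at $o$ we take as $S_0$. Apply Lemma 14 with a source of value set $A$ at $o$ and with $Y=A$, obtaining $\mathcal I_2$. The set $\mathcal I_1\cap\mathcal I_2$, with its component at $o$ reduced to $A$, is the required invariant.

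### 3.3. Proof of Proposition 15

**Stable sets.** There are countably many semilinear sets. We can therefore choose semilinear sets $S_0\supseteq S_1\supseteq\cdots\supseteq R$ such that every semilinear superset of $R$ contains some $S_j$. The *level* of $x$ is $\sup\{j:x\in S_j\}$, or $-1$ if $x\notin S_0$. Elements of $R$ have infinite level.

A semilinear set $A\subseteq S_0$ is *stable* if it contains the value of every block that has a child in $A$ whose level is minimal among its children. Stable sets are closed under $\to$, and finite unions of stable sets are stable. A stable set containing $R$ satisfies the proposition, since blocks without children have their values in $R$.

Let $\mathcal O$ be the open set of types that contain a stable set. By compactness, it suffices to show $\operatorname{cl}R\subseteq\mathcal O$. Suppose that the closed set $\mathcal Z=\operatorname{cl}R\setminus\mathcal O$ is nonempty.

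**A maximal type.** The relation $\to$ is tame. Indeed, add $1+l$ registers to the whole system, and a rule without arguments that produces $(1,x,x)$ at $o$. Then $(1,x,z)$ is reachable at $o$ exactly when $x\to z$, and Theorem 4 applies. So the sets $\operatorname{Post}(S)$ and $\operatorname{Pre}(S)$ of $\to$-successors and $\to$-predecessors of a semilinear set $S$ are tame.

Write $\tau\Rightarrow\tau'$ if $\operatorname{Post}(S)$ meets $S'$ for all $S\in\tau$ and $S'\in\tau'$. This relation is reflexive, and the set of successors of a type is closed. It is also transitive. Indeed, if $\tau\Rightarrow\tau'\Rightarrow\tau''$, $S\in\tau$ and $S''\in\tau''$, then $\tau'$ is in the closures of both $\operatorname{Post}(S)$ and $\operatorname{Pre}(S'')$. These sets meet by Lemma 13. The same argument shows that $\operatorname{cl}R$ is closed under $\Rightarrow$. So is $\mathcal O$, because stable sets are closed under $\to$.

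By compactness and Zorn's lemma, there is a minimal set $\mathcal M$ of the form $\{\tau'\in\mathcal Z:\tau\Rightarrow\tau'\}$ with $\tau\in\mathcal Z$. It is closed, and it is the set of successors in $\mathcal Z$ of each of its elements. Choose $\tau\in\mathcal M$ with $V=V_\tau$ of maximal dimension, and put $H_0=\operatorname{aff}\tau$. We shall construct a stable set in $\tau$, which is a contradiction.

By Lemma 13, $V$ contains a positive vector. A context that applies at one point of a coset of $V$ applies at all its points with large enough $V$-coordinates. For every bound, the set of points whose $V$-coordinates exceed that bound belongs to $\tau$.

**Finitely many cosets.** Let $\Sigma$ now be the set of cosets $H$ of $V$ such that some point of $H_0$ leads to a point of $H$, and some point of $H$ leads to a point of $H_0$. For $H\in\Sigma$, put
$$T_H=\{z-x:x\in H_0,\ z\in H,\ x\to z\}.$$
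The set $T=T_{H_0}$ is periodic and tame. Its cone is generated by the bases and the cones of finitely many pieces, so it is polyhedral. Fix $t_H\in T_H$, with $t_{H_0}=0$, and fix the effect $t_H'$ of a context from $H$ to $H_0$. Then $T_H+t_H'\subseteq T$.

The translate $\tau_H=\tau+t_H$ is a type with affine hull $H$, and $\tau\Rightarrow\tau_H$. We also have $\tau_H\Rightarrow\tau$. Given $S\in\tau$ and $S'\in\tau_H$, choose a linear set $c+F^*\subseteq S\cap(S'-t_H)$ in $\tau$ with $F$ spanning $V$. Some positive multiple $j(t_H+t_H')$ lies in $\mathbb ZF$. For $x=c+k\sum F$ with $k$ large,
$$S'\ni x+t_H\ \to\ x+j(t_H+t_H')\in S.$$
It follows that $\tau_H\in\mathcal M$.

If $\Sigma$ were infinite, the $\tau_H$ would have an accumulation point in $\mathcal M$. Its affine hull would contain infinitely many cosets of $V$, contrary to the choice of $\tau$. So $\Sigma$ is finite, and $N=\mathbb N^l\cap\bigcup\Sigma$ is semilinear.

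**Leaving these cosets.** Suppose $\tau\Rightarrow\tau'$ and $N\notin\tau'$. We claim that $\tau'\in\mathcal O$. Otherwise $\tau'\in\mathcal M$, so $\tau'\Rightarrow\tau$. Then $\tau'$ lies in the closures of $\operatorname{Post}(H_0)\setminus N$ and of $\operatorname{Pre}(H_0)$. These tame sets are disjoint by the definition of $\Sigma$, which contradicts Lemma 13.

By compactness, there is a stable set $A$ such that $N\cup A$ belongs to every successor of $\tau$. By compactness again, some $D\in\tau$ satisfies
$$\operatorname{Post}(D)\subseteq N\cup A.$$
Shrinking $D$, we assume that $D=c+F^*$ is as in Lemma 13(1) for $X=R$.

**A semilinear sequence.** Let $M=F^*+T$ and $G=\mathbb ZM$. The cone $C=\operatorname{cone}M$ is polyhedral and spans $V$. Write
$$C=\{v\in V:f(v)\ge0\text{ for all }f\in\Phi\},$$
where $\Phi$ is a finite set of integer linear forms, each nonzero on $V$. Since $T_H+t_H'\subseteq T$, we have $T_H\subseteq t_H+G$, and $m_{H,f}=\min f(T_H)$ exists. Also $m_{H_0,f}=0$.

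For every set $I$ of $V$-coordinates on which some element of $T$ is strictly negative, fix one such element $t_I$ and a witness $x\to x+t_I$ in $H_0$. Choose $B$ larger than all entries of these witnesses. Then $z-t_I\to z$ whenever $z\in H_0\cap\mathbb N^l$ has all its $V$-coordinates at least $B$.

Let $U$ be the set of points of $N$ that are reachable from a point of $H_0$ whose $V$-coordinates are at least $B$. Within each coset, $U$ is upward closed, so it is semilinear by Dickson's lemma. Define
$$W_n=\bigcup_{H\in\Sigma}\{z\in U\cap H:\ z-c\in t_H+G\ \text{ and }\ f(z-c)\ge n+m_{H,f}\text{ for all }f\in\Phi\}.$$
This sequence is decreasing and has three further properties.

- The condition $z\in W_n$ is semilinear in $(n,z)$.
- $W_n\in\tau$, because $D\setminus W_n$ lies in finitely many proper affine subspaces of $H_0$.
- $\operatorname{Post}(W_n)\cap N\subseteq W_n$. Indeed, if $x\to z$ with $x\in H\in\Sigma$ and $z\in H'\in\Sigma$, then $T_H+(z-x)\subseteq T_{H'}$.

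**Lemma 16.** *Every semilinear set $S\supseteq R\cap\operatorname{Post}(D)$ contains some $W_n$.*

*Proof.* Suppose $z_n\in W_n\setminus S$ for all $n$. Pass to a subsequence that lies in one coset $H$, above one minimal point of $U\cap H$, and in one linear component of the complement of $S$, with nondecreasing coefficient vectors.

Take a term $z$ and a much later term $z+w$. Then $w\ge0$, $w\in G\cap\operatorname{ri}C$, and $z+kw\notin S$ for all $k\in\mathbb N$. There is $x\in H_0$ with $x\to z$ whose $V$-coordinates are at least $B$. It satisfies $x-c\in G$. It suffices to find $k$ with $x+kw\in R\cap\operatorname{Post}(D)$, since $x+kw\to z+kw$.

*We may assume that $w$ is positive.* Otherwise, let $I$ be the set of $V$-coordinates where $w$ vanishes. We have $\operatorname{ri}C=\operatorname{ri}\operatorname{cone}F+\operatorname{ri}\operatorname{cone}T$, and the elements of the first summand are positive. So some element of $T$ is strictly negative on $I$, and $t_I$ is defined. For large $h$, the vector $w'=hw-t_I$ is positive and lies in $G\cap\operatorname{ri}C$. All points between $x+kw'$ and $x+khw$ are at least $x$, so $x+kw'\to x+khw$ by the choice of $B$. We can therefore replace $w$ by $w'$.

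Now write $x-c=e+t^+-t^-$ with $e\in\mathbb ZF$ and $t^\pm\in T$. For a small rational $\varepsilon>0$, the vector $w-\varepsilon(t^-+\sum F)$ lies in $\operatorname{ri}C$, so it has a multiple in $M$. Hence, for some $h\ge1$,
$$hw=p+t^-+t,$$
where $t\in T$ and $p$ is a combination of all of $F$ with positive integer coefficients.

For large $k$, the point $c+e+kp$ belongs to $D$, and to $R$ by Lemma 13. From it, apply the effect $t^++t$ once and the effect $t^-+t$ a further $k-1$ times. This ends at $x+khw$. The intermediate points stay within a bounded distance of the segment from $kp$ to $khw$. Both $p$ and $w$ are positive, so for large $k$ the two fixed contexts apply at every step. ∎

**A stable set in $\tau$.** By Lemma 13, a semilinear set separates $\operatorname{Post}(D)$ from $\operatorname{Pre}(\mathbb N^l\setminus(N\cup A))$. By Lemma 16, it contains $W_n$ for all $n$ beyond some $n_0$. Thus
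$$\operatorname{Post}(W_n)\subseteq W_n\cup A\qquad(n\ge n_0).$$

Add two registers to the inner system. As its source at $o$, take the outer runs together with a source for the semilinear set $\{(1,n,x):n\ge n_0,\ x\in W_n\}$. Every block of value $(1,n,z)$ has $z\in W_n\cup A$. Apply Lemma 14 to this semilinear property, and let $S'$ be the set of $y$ such that $(0,0,y)$ is in the resulting invariant at $o$.

The set $S'$ is semilinear and contains $R$. For **every** $n\ge n_0$, a block with one child in $W_n$ and all other children in $S'$ has its value in $W_n\cup A$.

Choose $j$ with $S_j\subseteq S'$. Then use Lemma 16 to choose $n\ge n_0$ with $W_n\subseteq S_j$. If a child of minimal level of a block is in $W_n$, all its children are in $S_j$, so its value is in $W_n\cup A$. As $A$ is stable, $W_n\cup A$ is stable too. It belongs to $\tau$, contradicting $\tau\notin\mathcal O$. This proves Proposition 15 and Theorem 11. ∎

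## 4. From EBVASS, FO²(<,+1,∼) and DTA# to nested systems

**Theorem 17.** *The following problems are decidable.*

1. *Reachability for EBVASS, also when the constraints are non-commutative and depend on the transition.*
2. *Satisfiability of FO²(<,+1,∼), extended with the document order, on finite data trees and forests.*
3. *Emptiness of DTA#.*

We reduce each problem to Corollary 12. We do not derive items 2 and 3 from the reductions in [8], because we could not verify their treatment of siblings. The last #-stuttering rule of [8] turns $a+\#+b$ into $a+b+\#$, which changes the relation between $a$ and $b$.

### 4.1. EBVASS

An EBVASS with $k$ counters runs on a labelled binary tree, starting with zero counters at the leaves. Its $\epsilon$-transitions increment or decrement a counter. Its up-transitions sum the counters of two children. Before the sum, each constraint $(i_1,i_2,i)$ may be used any number of times. One use removes a token from counter $i_1$ of one child and a token from counter $i_2$ of the other, and adds a token to counter $i$ of the result.

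Give all states dimension $k$. A state records the EBVASS state, the label of the current node, and whether an $\epsilon$-transition has been taken at that node. Leaves become rules without arguments, and $\epsilon$-transitions become unary rules.

An up-transition becomes a binary rule with the monotonicity parameters and two more parameters per constraint. Their columns in $(X_1,X_2,Z)$ are
$$(e_{i_1},e_{i_2},e_i)\qquad\text{and}\qquad(e_{i_2},e_{i_1},e_i).$$
For a non-commutative constraint, keep only the first. The runs of the two systems correspond, which proves item 1.

### 4.2. The logic

By Scott's normal form [5], after enlarging the alphabet we may assume that the sentence is
$$\forall x\forall y\,\chi\ \wedge\ \bigwedge_i\forall x\exists y\,\chi_i,$$
with $\chi$ and the $\chi_i$ quantifier-free.

**Building forests.** We build forests from the empty forest by two operations. The first forms $F+T$ by appending a tree to a forest. The second forms the tree $a(F)$, and we regard its new root as a second, one-node operand.

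The *position* of a node is *last* if it is the last root, *root* if it is another root, and *deep* otherwise. Its *kind* is its label together with its position. For either operation:

- the new kind of a node depends only on its operand and its old kind;
- the relations within each operand are unchanged;
- the navigational relations between nodes of different operands, including the document order, depend only on the operands and positions of those nodes.

**Configurations.** We describe data forests in which all pairs of nodes satisfy $\chi$. Each node carries a set of *pending* indices, which includes every $i$ for which it has no $\chi_i$-witness yet. The *profile* of a data value is the set of pairs (kind, pending set) of the nodes carrying it.

A *kernel* is a set of data values that contains, for each kind, two values occurring at nodes of that kind, or all such values if there are fewer than two. We use kernels of size at most twice the number of kinds.

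A state says whether we have a forest or a tree, and lists the profiles of the values in a kernel. The counters count the other occurring values by profile. The value of the last root is always in the kernel. So tree states need counters only for profiles with deep kinds alone, and we place these counters first. Forest states have a counter for every nonempty profile without a last kind.

**Rules.** Call a value *special* if it is in the kernel of either operand. A rule fixes the bounded list of special values and their profiles, possibly empty, in each operand. If a special value occurs in an operand outside its kernel, the constant part of the rule takes it from that operand's counters. A new root must satisfy $\chi(x,x)$, and its pending indices are those $i$ for which $\chi_i(x,x)$ fails.

Suppose an operand has a node of a given kind whose value differs from a given value. Then it has such a node with a value in its kernel. This has two consequences.

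- If two nodes from different operands and with different values violate $\chi$, then two such nodes with special values do. We keep only the rules with no such violation.
- Whether a node has a $\chi_i$-witness in the other operand is determined by the two profiles of its value, by the special list, and by the place of its value in that list, if any.

Let a value have profiles $s$ and $t$ in the two operands, one of which may be empty. It may receive the new profile $s'$ under two conditions. All pairs of nodes described by $s\times t$ must satisfy $\chi$ in both orders. And $s'$ must arise from $s$ and $t$ by updating positions and deleting *some* of the pending indices that have a witness in the other operand.

The rule makes one such choice for each special value. For the other values, it has one parameter for each permitted triple $(s,t,s')$, which counts the values treated in that way.

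The rule then selects a new kernel among the special values, and adds the remaining special values to the counters. This is possible: if a non-special value occurs at some kind, two kernel values of the same operand occur at the same old kind, and hence at the same new kind.

**Correctness.** The rules are monotone. In $F+T$, a non-special value that occurs in only one operand may keep its profile. In $a(F)$, a non-special value with deep kinds alone may keep its profile. These are exactly the counters for which monotonicity is required.

By induction, every reachable configuration describes an annotated data forest. In the induction step, we rename the data values of the operands so that they are shared as the rule and its parameters prescribe.

Conversely, building a model of the sentence and always deleting every witnessed index gives a run. The sentence is therefore satisfiable exactly when a configuration describing a tree (or a nonempty forest) with no pending index is reachable. This target is semilinear, which proves item 2.

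### 4.3. DTA#

A DTA# relabels a data forest by a nondeterministic finite-state transducer. It then requires each *class forest* to belong to a regular language $L$. The class forest of a value $d$ is obtained by relabelling with $\#$ all nodes whose value is not $d$. The syntactic congruence $\equiv$ of $L$ is computable and has finite index, and the definition of DTA# ensures
$$\#(\#(x))\equiv\#(x),\qquad \#(x)+\#\equiv\#(x)\equiv\#+\#(x).$$
In particular, every nonempty forest labelled only by $\#$ is equivalent to $\#$.

Use the two operations of Section 4.2. A state records whether we have a forest or a tree, a state of an automaton for the outputs of the transducer, and the $\equiv$-class for the value of the last root. The counters count the other occurring values by $\equiv$-class. Tree states have counters for the classes of trees with root $\#$. Forest states have counters for all classes $e$ with $e+\#\equiv e$, which include the former.

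The values of the last roots of the operands are treated by the constant part of each rule. For the other values, $F+T$ has parameters that produce $e+e'$ from a shared value, and $e+\#$ or $\#+e'$ from an unshared one. The operation $a(F)$ has parameters that produce $\#(e)$ from $e$. The displayed equivalences say that these rules are monotone.

As before, runs describe exactly the relabelled data forests. Acceptance requires that the output automaton accepts, and that $\#$ and the classes of all occurring values lie in $L$. This condition is semilinear, which proves item 3. ∎

## 5. Conclusion

The three problems studied in [8] are decidable, and remain so with the document order in the logic and non-commutative constraints in the counter model. In each case, a negative answer has a certificate that can be checked in Presburger arithmetic.

The proof gives no bound on the size of these certificates, and hence no complexity upper bound. Reachability for nested systems includes reachability for VASS, so it is Ackermann-hard. Its exact complexity remains open, as does that of FO²(<,+1,∼) on data trees.

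## References

1. C. Bizière, J. Leroux, G. Sutre. Bridging the gap between plain VASS and branching VASS. FoSSaCS 2026; arXiv:2609.15869.
2. C. Bizière, J. Leroux, G. Sutre. Solving the reachability problem for branching vector addition systems via semilinear inductive invariants. arXiv:2607.09558, 2026.
3. M. Bojańczyk, C. David, A. Muscholl, T. Schwentick, L. Segoufin. Two-variable logic on data words. *ACM Trans. Comput. Logic* 12(4), 2011.
4. M. Bojańczyk, A. Muscholl, T. Schwentick, L. Segoufin. Two-variable logic on data trees and XML reasoning. *J. ACM* 56(3), 2009.
5. E. Grädel, P. Kolaitis, M. Vardi. On the decision problem for two-variable first-order logic. *Bull. Symbolic Logic* 3(1), 1997.
6. R. Guttenberg, W. Czerwiński, S. Lasota. Reachability and related problems in vector addition systems with nested zero tests. LICS 2025; arXiv:2502.07660.
7. R. Guttenberg, E. Keskin, R. Meyer. PVASS reachability is decidable. LICS 2026; arXiv:2504.05015.
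8. F. Jacquemard, L. Segoufin, J. Dimino. FO²(<,+1,∼) on data trees, data tree automata and branching vector addition systems. *Log. Methods Comput. Sci.* 12(2:3), 2016.
9. P. Jančar. Decidability of a temporal logic problem for Petri nets. *Theoret. Comput. Sci.* 74(1), 1990.
10. J. Leroux. Vector addition systems reachability problem (a simpler solution). Turing-100, 2012.
11. J. Leroux, S. Schmitz. Demystifying reachability in vector addition systems. LICS 2015.
12. S. G. Simpson. Nonprovability of certain combinatorial properties of finite trees. In *Harvey Friedman's Research on the Foundations of Mathematics*, North-Holland, 1985.
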